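\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsfonts,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\ep}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\oH}{\overline H}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\an}{\mathbf a}

\begin{document}

\title[Sharp asymptotics for random perturbations of HJ equations]{Sharp asymptotics for random perturbations in the homogenization of Hamilton-Jacobi equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
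We find the first nonzero term in the expansion of the ergodic constant of a convex periodic Hamilton-Jacobi equation under a small random perturbation, in every dimension $d\geq2$. When the unperturbed optimal trajectories fill a quasi-periodic torus, nonnegative defects of density $\eta$ lower the constant by a multiple of $\eta^2$, attractive defects raise it by a multiple of $\eta^{2/(d+1)}$, and a centered perturbation of amplitude $\delta$ raises it by a multiple of $\delta^{4/3}$. Each coefficient is identified as the ground state energy of a continuum random variational problem. The third result proves, for media with finite range of dependence, the $4/3$ law of Kerstein and Ashurst for the speed of fronts. When the Aubry set is a periodic orbit, the term is of order $\eta$, and its coefficient is strictly smaller than the one predicted by a single defect.
\end{abstract}

\maketitle

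\section{Introduction}

We study how the ergodic constant of a convex, periodic, first order Hamilton-Jacobi equation responds to a small random perturbation in dimension $d\geq2$. The perturbation is either a dilute Bernoulli family of defects or a random field of small amplitude. In both cases we determine the leading term of the response, that is, its exponent and its coefficient.

For linear elliptic equations the dilute problem is well understood. Anantharaman and Le Bris \cite{ALB} proposed to compute the first order term in the density of defects from the problem with a single defect, and Duerinckx and Gloria \cite{DG} justified the expansion to all orders. The corresponding question for Hamilton-Jacobi equations was raised by Cardaliaguet, Le Bris and Souganidis \cite{CLS}. Let $H=H(p,x)$ be convex and superlinear in $p$ and $\Z^d$-periodic in $x$, and let $\oH$ be the constant for which the cell problem
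\begin{equation}\label{cell}
H(D\chi,x)=\oH\quad\text{in }\R^d
\end{equation}
has a periodic solution. Let $\oH_\eta$ be the ergodic constant of $H-\zeta_\eta$, where
\begin{equation}\label{bern}
\zeta_\eta(x):=\sum_{k\in\Z^d}X_k\,\zeta(x-k),
\end{equation}
the bump $\zeta$ is Lipschitz and compactly supported, and the $X_k$ are independent Bernoulli variables of parameter $\eta$. It is proved in \cite{CLS} that $0\leq\oH-\oH_\eta\leq C\eta$ if $\zeta\geq0$. It is also proved there that $\oH-\oH_\eta=o(\eta)$ if, in addition, $d\geq2$ and the Mather measure is unique, with full projected support and nonzero rotation vector. This leaves open the actual size of the effect, the case of bumps with negative values, and the case of a Mather measure with thin support.

Perturbations of small amplitude have an older history in the physics of flames and of geometric optics. Kerstein and Ashurst \cite{KA} predicted that a weak random flow of intensity $\delta$ speeds up a front by an amount of order $\delta^{4/3}$, and not $\delta^2$ as a formal expansion would suggest. Mayo and Kerstein \cite{MK} argued that the coefficient is given by the inviscid Burgers equation with a force which is white in time. We are not aware of a proof of these predictions.

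We now describe the results informally. The hypotheses are in Section~2 and the precise statements are in Sections~4--6. Suppose first that the optimal trajectories of \eqref{cell} become, after a periodic change of variables, straight lines with an irrational velocity $e$. This is the situation provided by KAM theory. It is more restrictive than the hypothesis of \cite{CLS}, but it includes the examples given there. Let $B$ be the Hessian of the unperturbed effective Hamiltonian in the directions orthogonal to $e$.

For a nonnegative bump we prove in Theorem~\ref{thm:rep} that
\begin{equation}\label{i1}
\oH_\eta=\oH-\Gamma_{\rm rep}\,\eta^2+o(\eta^2)\quad\text{with }0<\Gamma_{\rm rep}<\infty.
\end{equation}
The constant $\Gamma_{\rm rep}$ is the least kinetic energy per unit time of a path which avoids a Poisson family of screens. Each screen is the shadow cast by $\{\zeta>0\}$ along the unperturbed trajectories. In particular, the height of the bump plays no role. If $d=2$ and the shadow is an interval of length $w$, then $\Gamma_{\rm rep}=c_*|e|^2w^4/B$ for a universal constant $c_*$.

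For a bump of arbitrary sign which cannot trap trajectories, we prove in Theorem~\ref{thm:att} that
\begin{equation}\label{i2}
\oH_\eta=\oH+c_d\big(|e|^2\,g^{2d}\det B\big)^{\frac1{d+1}}\eta^{\frac2{d+1}}+o\big(\eta^{\frac2{d+1}}\big).
\end{equation}
Here $c_d>0$ depends only on the dimension, and $g\geq0$ is the largest amount of action which can be saved in passing one defect. Thus a formula of Clausius-Mossotti type holds, but it is not linear in $\eta$.

For the Hamiltonian $H-\delta V$, where $V$ is a centered random field with finite range of dependence, we prove in Theorem~\ref{thm:weak} that the ergodic constant is
\begin{equation}\label{i3}
\oH+\Gamma_{\rm weak}\,\delta^{4/3}+o(\delta^{4/3}).
\end{equation}
The coefficient depends on $V$ only through its covariance integrated along the trajectories, and it is positive unless this function vanishes identically. The predictions of \cite{KA,MK} for the eikonal equation and the G-equation follow in Corollary~\ref{cor:front}.

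Finally we consider the opposite dynamical situation, in which the Aubry set is a periodic orbit. Theorem~\ref{thm:orb} says that, for $\zeta\geq0$, the ratio $(\oH-\oH_\eta)/\eta$ has a limit. If the bumps meet the orbit, the limit is positive and strictly smaller than the value computed from one defect. So the principle of \cite{ALB} fails even when the response is linear. For a class of bumps in the plane we compute the limit in closed form in Corollary~\ref{cor:wall}.

The exponents are easy to guess. Tilting a trajectory by an angle $\theta$ costs $\theta^2$ per unit time. A nonnegative bump has to be dodged once in a time $1/\eta$, which gives $\theta=\eta$. A trajectory which spends a unit of action in looking for an attractive bump explores a volume $\theta^{-(d+1)}$, which gives $\theta^{d+1}=\eta$. In a weak field, moving sideways by one correlation length takes a time $1/\theta$, costs $\theta$ and gains $\delta\theta^{-1/2}$, which gives $\theta=\delta^{2/3}$.

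Accordingly, the proofs begin with an anisotropic rescaling, under which the action converges on bounded sets to that of a continuum model. This is not enough, because the ergodic constant is defined by an infinite time limit which is taken first, and long optimal trajectories seek out the rare regions where the approximation is poor. The main point is to exchange the two limits. We do so by showing that any trajectory of moderate action spends only a small fraction of its time in such regions and gains little there.

We end this overview with some earlier work. Periodic homogenization is due to Lions, Papanicolaou and Varadhan \cite{LPV}, and random homogenization to Souganidis \cite{S} and Rezakhanlou and Tarver \cite{RT}. Defects which do trap trajectories were studied by Achdou and Le Bris \cite{AcLB}. In first passage percolation on $\Z^d$, dilute asymptotics were obtained by Basdevant, Enriquez and Gerin \cite{BEG} and by Basdevant, Gou\'er\'e and Th\'eret \cite{BGT1}. The use of the exclusion process in Corollary~\ref{cor:wall} is an idea of \cite{BEG}. The exponent in \eqref{i2} appears, as an order of magnitude for a Boolean model, in \cite{BGT2}. For $d=2$ the limit model behind \eqref{i2} is the one of Bakhtin, Cator and Khanin \cite{BCK}. The action behind \eqref{i3} is defined by integration by parts, as in E, Khanin, Mazel and Sinai \cite{EKMS}. Our exchange of limits is in the spirit of the continuity theorem of Cox and Kesten \cite{CK}, and it uses the bound of Martin \cite{M} on greedy lattice animals.

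\subsection*{Organization of the paper}
Section~2 contains the assumptions and the estimates on the unperturbed action. The exchange of limits is proved in Section~3. It is applied to \eqref{i1} and \eqref{i2} in Section~4, to \eqref{i3} in Section~5, and to periodic orbits in Section~6.

\subsection*{Notation and terminology}
Throughout, $d\geq2$, $Q$ is the unit cube, and $r^\pm:=\max(\pm r,0)$. Curves in $\R^d$ are Lipschitz. The positive constants $C$ and $c$ may change from line to line and do not depend on the small parameter. A family of random variables has \emph{range} $r$ if subfamilies indexed by sets at distance larger than $r$ are independent. It has \emph{bounded moments} if each moment is bounded uniformly in the index and in the small parameter. Limits as $T\to\infty$ of random quantities are taken in probability.

\subsection*{The random setting}
Every perturbation $f$ below is bounded, Lipschitz, $\Z^d$-stationary and of finite range. We denote by $\oH_f$ the ergodic constant of $H-f$ and set $L(v,x):=\sup_p\{-\la p,v\ra-H(p,x)\}$. By \cite{S,RT}, almost surely,
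\begin{equation}\label{control}
\oH-\oH_f=\lim_{t\to\infty}\frac1t\inf_{\gamma(0)=0}\int_0^t\big(L(\dot\gamma,\gamma)+\oH+f(\gamma)\big).
\end{equation}
Other slopes $P$ are covered by replacing $H$ with $H(P+\cdot,\cdot)$.

\section{The assumptions and preliminary estimates}

\subsection*{The Hamiltonian}
We always assume that $H\in C^2(\R^d\times\R^d)$ is $\Z^d$-periodic in $x$, that $D^2_{pp}H>0$, and that $H(p,x)/|p|\to\infty$ as $|p|\to\infty$, uniformly in $x$. Given a periodic $C^1$ subsolution $\chi$ of \eqref{cell}, we set
\[
\ell(v,x):=L(v,x)+\oH+\la D\chi(x),v\ra\ \geq\ \oH-H(D\chi(x),x)\ \geq\ 0 .
\]
Since $\chi$ is bounded, $L+\oH$ may be replaced by $\ell$ in \eqref{control}. We work under one of the two assumptions (T) and (O) below. Each provides a vector $e\neq0$. We write $E:=e^\perp$ and denote by $\pi$ the orthogonal projection on $E$.

\subsection*{A quasi-periodic torus}
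The first assumption is the following.
\begin{itemize}
\item[(T)] Equation \eqref{cell} has a periodic $C^1$ solution $\chi$. There are a vector $e$ with rationally independent components and a $C^2$ diffeomorphism $\Phi$ of $\R^d$, commuting with integer translations, such that $D\Phi\,e=-D_pH(D\chi(\Phi),\Phi)$.
\end{itemize}
It holds, with $\Phi$ the identity, if $H=H(p)$ and $DH(0)$ has rationally independent components. By the KAM theorem \cite{P}, it holds for $\frac12|P+p|^2-V_0(x)$, with $V_0$ smooth, periodic and small, for all $P$ in a given ball outside a set of small measure. We define
\[
A:=D\Phi^{-1}\,D^2_{pp}H(D\chi(\Phi),\Phi)\,D\Phi^{-T},\qquad \overline A:=\int_QA(x)\,dx,\qquad B:=\pi\overline A|_E ,
\]
where $D\Phi^{-1}$ is the inverse of the matrix $D\Phi$. For a path $Y$ in $E$ we set
\[
I(Y):=\frac12\int\la B^{-1}\dot Y,\dot Y\ra\,ds .
\]

In all proofs under (T) we change variables by $\Phi$. Thus $\ell(v,x)$ stands for $\ell(D\Phi(x)v,\Phi(x))$ and $f$ for $f\circ\Phi$. This preserves \eqref{control}, the form \eqref{bern}, stationarity and finite range. Now $\ell(\cdot,x)$ is convex and vanishes only at $e$, and, uniformly in $x$,
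\begin{equation}\label{quad}
\ell(e+\xi,x)\geq c\min(|\xi|^2,|\xi|),\qquad \ell(e+\xi,x)=\tfrac12\la A(x)^{-1}\xi,\xi\ra+o(|\xi|^2)\ \text{ as }\xi\to0 .
\end{equation}

\subsection*{A periodic orbit}
The second assumption is the following.
\begin{itemize}
\item[(O)] The Aubry set of \eqref{cell} is one periodic orbit. Its lift $\gamma_0$ to $\R^d$ satisfies $\gamma_0(t+T_0)=\gamma_0(t)+k_0$, where $T_0>0$ and $k_0\in\Z^d\setminus\{0\}$ is primitive.
\end{itemize}
In this case $e:=k_0/T_0$, and $\Lambda:=\pi\Z^d$ is a lattice in $E$. The orbit is an embedded circle in the torus, because the Aubry set is a graph. Its lifts are the disjoint \emph{lines} $\cO_y:=\gamma_0(\R)+k$, where $y=\pi k\in\Lambda$. By Fathi and Siconolfi \cite{FS}, \eqref{cell} has a periodic $C^1$ subsolution which is strict outside the projected Aubry set. We use it to define $\ell$. Then $\ell$ is continuous and superlinear, and it vanishes exactly at the points $(\dot\gamma_0(t),\gamma_0(t)+k)$.

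Under (T), $\Lambda$ denotes an arbitrary fixed lattice in $E$.

\subsection*{The rescaled variables}
We use three scales $\ep,\kappa,a$, chosen as follows.
\[
\begin{array}{l|ccc}
&\ep&\kappa&a\\ \hline
\text{(T), nonnegative bumps}&\eta&1&\eta\\
\text{(T), bumps of arbitrary sign}&\eta^{2/(d+1)}&\eta^{1/(d+1)}&1\\
\text{(T), small amplitude}&\delta^{2/3}&1&\delta^{2/3}\\
\text{(O), nonnegative bumps}&\eta&1&1
\end{array}
\]
The rescaled coordinates of $x\in\R^d$ and the rescaled time are
\[
s:=\ep\la x,e\ra/|e|^2,\qquad y:=\kappa\,\pi x,\qquad \sigma:=\ep t .
\]
The closed unit cubes of the grid in $\R\times E\simeq\R^d$ are called \emph{cells}. For a curve $\gamma$ and a set $J$ of times, let $N(J)$ be the number of cells met during $J$, and set
\[
\tau(J):=\ep|J|,\qquad \cE(J):=\frac1a\int_J\ell(\dot\gamma,\gamma)\,dt,\qquad \cA(J):=\cE(J)+\frac1a\int_Jf(\gamma)\,dt .
\]
We omit $J$ when it is the whole interval of definition. By \eqref{control},
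\begin{equation}\label{mu}
\mu_\ep:=\frac{\oH-\oH_f}{\ep a}=\lim_{\tau\to\infty}\frac1\tau\inf\cA,
\end{equation}
the infimum being over the curves from $0$ of rescaled duration $\tau$. Our goal is the limit of $\mu_\ep$.

\begin{lem}\label{lem:length}
Let $\Delta s$ be the increment of $s$ along a curve. Then
\begin{equation}\label{length}
|\Delta s-\tau|\leq o(1)(1+\tau+\cE)\quad\text{and}\quad N\leq C(1+\tau+\cE),
\end{equation}
where $o(1)\to0$ as $\ep\to0$, uniformly in the curve. Under {\rm(T)}, for every $\rho>0$ and all small $\ep$,
\begin{equation}\label{length2}
N\leq\rho\,\cE+C_\rho(1+\tau).
\end{equation}
\end{lem}

\begin{proof}
Assume (T), and set $\theta:=\ep/\kappa$ and $\xi:=\dot\gamma-e$. Then $\theta\to0$, $\ep a=\theta^2$, and
\[
\cE=\int\theta^{-2}\ell\,d\sigma,\qquad \frac{dy}{d\sigma}=\frac{\pi\xi}\theta,\qquad\Big|\frac{ds}{d\sigma}-1\Big|\leq\frac{|\xi|}{|e|}.
\]
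Considering separately $|\xi|\leq1$ and $|\xi|>1$ in \eqref{quad}, we find
\begin{equation}\label{ui}
\theta^{-1}|\xi|\leq\rho\,\theta^{-2}\ell+C/\rho\quad\text{whenever }\theta\leq c\rho .
\end{equation}
The claims follow, since a rescaled curve of length $r$ meets at most $C(1+r)$ cells.

Assume (O). The function equal to $\pi x-y$ in a thin tube around each $\cO_y$ is periodic. Subtracting a cutoff of it from $\pi x$ gives a smooth map $\Pi$ such that $\Pi-\pi$ is periodic and $\Pi=y$ near $\cO_y$. Likewise $t-\la\gamma_0(t),e\ra/|e|^2$ is a $C^1$ function on the circle. Adding a periodic extension of it to $\la x,e\ra/|e|^2$ gives a function $\Sigma$ whose derivative along the lines is $1$. By compactness and superlinearity, for every $\rho>0$,
\begin{equation}\label{forms}
|D\Pi(x)v|\leq C\ell(v,x)\quad\text{and}\quad|\la D\Sigma(x),v\ra-1|\leq\rho+C_\rho\ell(v,x).
\end{equation}
Hence $|\Delta s-\tau|\leq\rho\tau+C_\rho\ep(1+\cE)$. Moreover the rescaled curve stays at a bounded distance from $(\ep\Sigma(\gamma),\Pi(\gamma))$, whose length is at most $C(\tau+\cE)$.
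\end{proof}

The next lemma identifies the limit of $\cE$. The origin of the rescaled coordinates is allowed to depend on $\ep$.

\begin{lem}\label{lem:gamma}
Assume {\rm(T)} and let $\ep\to0$ along a sequence.
\begin{itemize}
\item[(i)] Consider curves with bounded $\cE$ from a bounded subset of $\{s=0\}$ to $\{s=T\}$. Then $\tau\to T$ and $s(\sigma)-\sigma\to0$ uniformly. Along a subsequence, $y(\sigma)$ converges uniformly to some $Y\in H^1(0,T)$, and the derivatives converge weakly in $L^1$. On every subinterval, $\liminf\cE\geq I(Y)$.
\item[(ii)] Suppose that the rescaled coordinates of $x_\ep$ and $x_\ep'$ converge to $(s_1,y_1)$ and $(s_2,y_2)$, with $s_1<s_2$. Let $Y$ be the affine path between these points. Then $x_\ep$ and $x'_\ep$ are joined by curves along which $s$ increases, which converge to the graph of $Y$, and for which $\cE\to I(Y)$.
\end{itemize}
\end{lem}

\begin{proof}
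The statements on $\tau$ and $s$ follow from \eqref{length}. By \eqref{ui}, the functions $\xi/\theta$ are uniformly integrable, which gives the compactness. If $F(x):=\exp(2\pi i\la k,x\ra)$ with $k\in\Z^d\setminus\{0\}$, the derivative of $F(\gamma)$ is a constant multiple of $\la k,e+\xi\ra F(\gamma)$. Therefore, on any interval,
\[
|\la k,e\ra|\,\Big|\int F(\gamma)\,d\sigma\Big|\leq\ep+|k|\int|\xi|\,d\sigma\to0 .
\]
It follows that $A(\gamma)\rightharpoonup\overline A$ weakly-$*$ in $L^\infty(d\sigma)$. Next, \eqref{quad} gives
\[
\ell(e+\xi,x)\geq\la q,\xi\ra-\tfrac12\la A(x)q,q\ra-o(|q|^2)\quad\text{as }q\to0,
\]
uniformly in $\xi$ and $x$. We take $q=\theta\phi(\sigma)$, with $\phi$ continuous and $E$-valued, and obtain
\[
\liminf\cE\geq\int\big(\la\phi,\dot Y\ra-\tfrac12\la B\phi,\phi\ra\big)\,d\sigma .
\]
The supremum over $\phi$ is $I(Y)$, and (i) is proved.

For (ii), let $\phi:=B^{-1}\dot Y$ and let $\gamma$ solve $\dot\gamma=e+\theta A(\gamma)\phi$ with $\gamma(0)=x_\ep$. By the weak convergence above,
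\[
\frac{dy}{d\sigma}=\pi A(\gamma)\phi\rightharpoonup\dot Y\quad\text{and}\quad\theta^{-2}\ell=\tfrac12\la A(\gamma)\phi,\phi\ra+o(1)\rightharpoonup\tfrac12\la B^{-1}\dot Y,\dot Y\ra .
\]
We stop when $s=s_2-\rho$ and go straight to $x'_\ep$ with a velocity $e+\xi$, $\xi\in E$. Since $|\xi|\leq C\theta$ for small $\ep$, this adds at most $C\rho$ to $\cE$. Finally we let $\rho\to0$ slowly with $\ep$.
\end{proof}

\subsection*{Sums over connected sets}
The cells met by a curve form a connected subset of $\Z^d$. This will be used through the following lemma.

\begin{lem}\label{lem:animal}
Let $(Z_j)_{j\in\Z^d}$ be nonnegative, of range $r\in\N$, with $\E[Z_j^{2d}]\leq\beta^{2d}$. Almost surely, for all large $n$, every connected set $F\ni0$ with at most $n$ elements satisfies $\sum_{j\in F}Z_j\leq C(d,r)\beta n$.
\end{lem}

\begin{proof}
For i.i.d. variables, Theorem~1.1 of \cite{M} states that the maximum of the sum, divided by $n$, converges almost surely to a constant not larger than $C(d)\int_0^\infty\P[Z_0>t]^{1/d}dt$, provided the integral is finite. In general, tile $\Z^d$ by cubes of side $r+1$ and fix a position within the tile. The corresponding variables are independent. They are dominated by i.i.d. variables with tail $\min(1,(\beta/t)^{2d})$, for which the integral equals $2\beta$. The tiles met by $F$ form a connected set with at most $n$ elements. We conclude by summing over the positions.
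\end{proof}

\section{The exchange of limits}

We show that $\mu_\ep$ converges as soon as the rescaled action converges locally and satisfies two a priori bounds.

By a \emph{limit model} we mean a random action $\cA_0(Y)\in(-\infty,\infty]$, defined on paths $s\mapsto Y(s)$ and additive under concatenation. The paths are in $H^1$ under (T), and are piecewise constant with values in $\Lambda$ under (O). The law of the underlying medium is invariant under $\Z\times\Lambda$, and its restrictions to distant slabs $\{s_1\leq s\leq s_2\}$ are independent.

For $\ep>0$ we allow $\cA$ to be modified by the increment along the curve of a bounded function of $x$, which does not change \eqref{mu}. The action of a curve must remain determined by the medium within rescaled distance $C$ of it. A \emph{record time} of a curve is a time at which $s$ is not smaller than its earlier values. Here are the hypotheses.

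\smallskip
\noindent\textbf{(H1) Coercivity.} There is a class of curves, called \emph{tame}, with the following two properties. First, given $\lambda\in\R$, for small $\ep$ every curve can be replaced by a tame one with the same endpoints without increasing $\cA-\lambda\tau$. Second, if the curve is tame and $J$ is a finite union of intervals which begin at record times, then
\begin{equation}\label{H1}
\cA(J)\geq\tfrac14\cE(J)-\sum_{j\text{ met during }J}Z_j .
\end{equation}
The variables $Z_j\geq0$ are indexed by the cells and have range $C$ and bounded moments. Under (T), the limit model satisfies the same inequality for whole paths, with $I$ in place of $\cE$. Under (O), $Z_j=0$, and $\cA_0(Y)$ is at least $c$ times the total variation of $Y$.

\smallskip
\noindent\textbf{(H2) Connections.} For $\ep\geq0$, each $z=(i,y)\in\Z\times\Lambda$ has an \emph{anchor} $\an_z$, a possibly random point of $\{s=i\}$. The choice is stationary when $\ep=0$. For $z'=(i',y')$ with $i'>i$, let $S_\ep(z,z')$ be the infimum of the action from $\an_z$ to $\an_{z'}$ within $\{i-1\leq s\leq i'+1\}$. It is determined by the medium in $\{i-C\leq s\leq i'+C\}$. Moreover:
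\begin{itemize}
\item[(a)] For every $r$, the variables $S_\ep((i,y),(i+1,y'))^+$ with $|y-y'|\leq r$ have bounded moments.
\item[(b)] Let $K,\beta>0$. With probability tending to $1$ as $T\to\infty$, for every path on $[0,T]$ with $|Y|\leq KT$ and $\cA_0(Y)\leq KT$ there are $z,z'$ such that
\[
|i|,\,|i'-T|\leq\beta T,\qquad|y|,\,|y'|\leq2KT,\qquad S_0(z,z')\leq\cA_0(Y)+\beta T .
\]
\item[(c)] Almost surely, in the limit model, the origin is joined to $\an_{(1,0)}$ by a path of finite action, and the actions of the constant paths of duration at most $1$ from $\an_0$ are bounded above.
\end{itemize}

\smallskip
\noindent\textbf{(H3) Local convergence.} Consider any sequence $\ep\to0$ and any choice of origins in $\Z\times\Lambda$. The media seen from these origins can be coupled with the limit model so that, almost surely:
\begin{itemize}
\item[(a)] Let $T\in\N$. Suppose that, along a subsequence, there are curves from $\{s=0\}$ to $\{s=T\}$ with bounded $\cE$, with $|y|\leq r$ and with $\cA\leq m$. Then there is a path on $[0,T]$ with $|Y|\leq r+C$ and $\cA_0(Y)\leq m$.
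\item[(b)] $\limsup S_\ep(0,z)\leq S_0(0,z)$ for all $z\in\N\times\Lambda$.
\end{itemize}

\begin{thm}\label{thm:exchange}
Assume {\rm(H1)--(H3)}. Then the limit
\begin{equation}\label{Gamma}
\Gamma:=\lim_{T\to\infty}\frac1T\inf\big\{\cA_0(Y):\ Y\text{ is a path on }[0,T],\ Y(0)=0\big\}
\end{equation}
exists and is a finite constant. Moreover $\Gamma\leq\E[S_0(0,(1,0))]$ and $\lim_{\ep\to0}\mu_\ep=\Gamma$.
\end{thm}

We first record a consequence of (H1). By \eqref{H1}, Lemma~\ref{lem:animal} and Lemma~\ref{lem:length}, for small $\ep$, almost surely, all tame curves from $0$ with $N+\tau$ large enough satisfy
\begin{equation}\label{apriori}
\cE+N\leq C(\tau+\cA^+).
\end{equation}
The constant does not depend on $\ep$. In the same way, with probability tending to $1$, all limit paths on $[0,T]$ from the origin satisfy
\begin{equation}\label{apriori0}
\cA_0(Y)\geq-CT\quad\text{and}\quad\sup|Y|\leq C(T+\cA_0(Y)^+).
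\end{equation}
Under (T) they also satisfy $I(Y)\leq C(T+\cA_0(Y)^+)$.

The proof of the theorem has three parts. The first concerns the limit model alone.

\subsection*{The limit model}
For $z=(i,y)\in\N\times\Lambda$, Kingman's subadditive theorem and (H2a) give, almost surely,
\[
\lim_{n\to\infty}\frac{S_0(0,nz)}{ni}=\inf_n\frac{\E[S_0(0,nz)]}{ni}=:\Gamma(z).
\]
Let $\Gamma:=\inf_z\Gamma(z)$. By (H2c) and \eqref{apriori0}, $\Gamma>-\infty$, and clearly $\Gamma\leq\E[S_0(0,(1,0))]$.

\begin{lem}\label{lem:uniform}
Let $K,\rho>0$. With probability tending to $1$ as $T\to\infty$, every path on $[0,T]$ with $|Y|\leq KT$ satisfies $\cA_0(Y)>(\Gamma-\rho)T$.
\end{lem}

\begin{proof}
We may assume that $K\geq\Gamma$ and $\cA_0(Y)\leq KT$. Fix a small $\beta>0$, let $u:=\lceil\beta T\rceil$, and take $z,z'$ from (H2b). There is a point $\bar z$ of the coarse lattice $u(\Z\times\Lambda)$ which precedes $z$ by a time between $u$ and $2u$ and is within distance $Cu$ of it. Similarly there is a coarse point $\bar z'$ which follows $z'$.

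Join $\bar z$ to $z$ by a deterministic chain of steps of duration $1$ and bounded length. By (H2a), $S_0(\bar z,z)$ is at most a sum of $2u$ variables with finite range and bounded moments. Rosenthal's inequality shows that it exceeds $Cu$ with a probability smaller than any power of $T$. The same is true of $S_0(z',\bar z')$. There are only polynomially many choices for $z$ and $z'$. Hence, with probability tending to $1$, for all the paths considered,
\[
S_0(\bar z,\bar z')\leq\cA_0(Y)+C\beta T,
\]
where $C$ does not depend on $\beta$. On the other hand, $(\bar z/u,\bar z'/u)$ belongs to a finite set which does not depend on $T$. By stationarity and the definition of $\Gamma$, with probability tending to $1$ all these pairs satisfy $S_0(\bar z,\bar z')\geq(\Gamma-C\beta)T$. It remains to take $\beta$ small.
\end{proof}

The lemma and \eqref{apriori0} give the lower bound in \eqref{Gamma}. For the upper bound, fix $z$. Go from the origin to $\an_{(1,0)}$, then to the last anchor $\an_{(1,0)+nz}$ before time $T$, and finish with a bounded number of unit steps and a constant piece. By (H2a) and (H2c), this costs at most $\Gamma(z)T+o(T)$.

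\subsection*{The upper bound for $\mu_\ep$}
Fix $\rho>0$. Choose $z=(T,y)$ and $m$ such that $\E[\max(S_0(0,z),-m)]<(\Gamma+\rho)T$. The variables
\[
\max\big(S_\ep(iz,(i+1)z),-m\big),\qquad i\geq0,
\]
have finite range, and they have bounded moments by (H2a). By (H3b) and uniform integrability, their expectations are all at most $(\Gamma+\rho)T$ when $\ep$ is small. Here we use that the origins in (H3) are arbitrary.

The strong law of large numbers now provides, for all large $n$, a curve from $0$ with $\Delta s=nT$ and $\cA\leq(\Gamma+2\rho)nT$. By (H1) we may take it tame. Then \eqref{apriori} and \eqref{length} give $\tau=(1+o(1))nT$, where $o(1)$ tends to $0$ with $\ep$. By \eqref{mu}, $\mu_\ep\leq\Gamma+3\rho$ for small $\ep$.

\subsection*{The lower bound for $\mu_\ep$}
Fix $\rho\in(0,1)$ and set $\lambda:=\Gamma-3\rho$. We choose, in this order, large numbers $R$, $K$ and $T\in\N$, and then take $\ep$ small. Assume that $\mu_\ep<\lambda$. By \eqref{mu} and (H1), almost surely there are tame curves from $0$ with $\cA-\lambda\tau\to-\infty$. Their durations tend to infinity. We consider one of them, with $\tau$ very large. By \eqref{apriori},
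\[
\cA\leq\lambda\tau\quad\text{and}\quad\cE+N\leq C\tau .
\]
Cut the curve into \emph{blocks} at the times when it first reaches $\{s=T\},\{s=2T\},\dots$. By \eqref{length}, the durations $\tau_i$ of the complete blocks satisfy $\sum_i|\tau_i-T|\leq o(1)\tau$, and the last, incomplete block has duration at most $T+o(1)\tau$.

Tile $\R\times E$ by cubes of side $T$. We call a cube lying in $\{iT\leq s\leq(i+1)T\}$ \emph{bad} if some curve from its face in $\{s=iT\}$ to $\{s=(i+1)T\}$ satisfies
\[
\cE\leq KT\quad\text{and}\quad\cA\leq(\Gamma-\rho)T .
\]
By \eqref{length}, such a curve stays within distance $CKT$ of the cube. Thus, on the lattice of cubes, the indicators of the bad cubes have range $CK$. By (H3a) and Lemma~\ref{lem:uniform},
\[
\lim_{T\to\infty}\ \limsup_{\ep\to0}\ \sup_{\text{cubes}}\P[\text{the cube is bad}]=0 .
\]
Our curve meets at most $C(1+N/T)\leq C\tau/T$ cubes, and different blocks start from different cubes. By Lemma~\ref{lem:animal}, if $T$ is large and $\ep$ is small, at most $\tau/(KT)$ blocks start from a bad cube.

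Let $J$ be the union of these blocks, of the blocks with $\cE>KT$, and of the last block. It consists of at most $C\tau/(KT)$ blocks, and $\tau(J)\leq C\tau/K$. Each of the other blocks has action larger than $(\Gamma-\rho)T$. Hence
\begin{equation}\label{goodblocks}
\cA-\cA(J)\geq(\Gamma-\rho-C/K)\tau .
\end{equation}

It remains to see that little is gained during $J$. Write $Z_j\leq R+Z_j\mathbf 1_{\{Z_j>R\}}$. The $L^{2d}$ norm of the last term is at most $C/R$. By Lemma~\ref{lem:animal}, its sum over all the cells met by the curve is at most $C\tau/R$. Under (T), \eqref{length2} applied to each block of $J$ gives $RN(J)\leq\frac14\cE(J)+C_R\tau/K$. Therefore \eqref{H1} yields
\[
\cA(J)\geq-(C/R+C_R/K)\tau .
\]
Under (O) we simply have $\cA(J)\geq0$. Together with \eqref{goodblocks}, this gives $\cA\geq(\Gamma-2\rho)\tau$ if $R$ and then $K$ are large. This contradicts $\cA\leq\lambda\tau$, and Theorem~\ref{thm:exchange} is proved. \qed

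\subsection*{A sufficient condition for the connections}
In three of the four applications $\an_z=z$ in the limit model, and the following holds for every $r$. Any two points of $[i-2,i+2]\times B(y,r)$ whose times differ by at least $1$ (and which lie over $\Lambda$ under (O)) are joined by a path of action at most $M_{i,y}$, where the $M_{i,y}$ have bounded moments. Then (H2b) is automatic. Indeed, we extend the path to lattice points at times $-1$ and $\lceil T\rceil+1$, and the maximum of polynomially many $M_{i,y}$ is $o(T)$ in probability.

\section{Dilute perturbations of a quasi-periodic medium}

In this section $f=\zeta_\eta$, and $\cP$ is a Poisson process on $\R\times E$ with intensity $|e|$. For a nonnegative bump we define its shadow by
\[
\cK:=\pi\{\zeta\circ\Phi>0\}.
\]
A path $Y$ is \emph{admissible} if $Y(s)\notin y+\cK$ for all $(s,y)\in\cP$ with $s$ in its interval of definition.

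\begin{thm}\label{thm:rep}
Assume {\rm(T)}, $\zeta\geq0$ and $\zeta\not\equiv0$. Then
\[
\lim_{\eta\to0}\frac{\oH-\oH_\eta}{\eta^2}=\Gamma_{\rm rep}:=\lim_{T\to\infty}\frac1T\inf\big\{I(Y):\ Y\text{ admissible on }[0,T],\ Y(0)=0\big\},
\]
and $0<\Gamma_{\rm rep}<\infty$. If $d=2$ and $\cK$ is an interval of length $w$, then $\Gamma_{\rm rep}=c_*|e|^2w^4/B$, where $c_*$ is a universal constant.
\end{thm}

For a bump of arbitrary sign we have to exclude trapping, since a closed curve of negative action changes the ergodic constant by an amount which does not vanish with $\eta$. We assume that there is $c>0$ such that
\begin{equation}\label{notrap}
\int_0^t\Big(L(\dot\gamma,\gamma)+\oH-\sum_{k\in\Z^d}\zeta^-(\gamma-k)\Big)\geq ct\quad\text{whenever }\gamma(t)=\gamma(0)\text{ in }\R^d .
\end{equation}
For $H=\frac12|P+p|^2$ this holds if $\sup\sum_k\zeta^-(\cdot-k)<\frac12|P|^2$. The \emph{gain} of the bump is
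\[
g:=-\inf\Big\{\int\big(\ell(\dot\gamma,\gamma)+\zeta(\gamma)\big)dt:\ \gamma\text{ goes from }\{\la x,e\ra\leq-R\}\text{ to }\{\la x,e\ra\geq R\}\Big\}.
\]
A curve can be extended at no cost along the unperturbed trajectories. Hence, for large $R$, $g$ does not depend on $R$ and is not affected by the change of variables. We have $g\geq0$, and $g>0$ if the integral of $\zeta$ along some unperturbed trajectory is negative. We shall see that $g<\infty$.

\begin{thm}\label{thm:att}
Assume {\rm(T)} and \eqref{notrap}. Then
\[
\lim_{\eta\to0}\frac{\oH_\eta-\oH}{\eta^{2/(d+1)}}=c_d\big(|e|^2\,g^{2d}\det B\big)^{\frac1{d+1}} .
\]
If $n(Y)$ denotes the number of points of a unit Poisson process of $\R\times\R^{d-1}$ on the graph of $Y$, then
\[
c_d=\lim_{T\to\infty}\frac1T\sup_{Y(0)=0}\Big(n(Y)-\frac12\int_0^T|\dot Y|^2\Big)\in(0,\infty).
\]
\end{thm}

We call \emph{defects} the rescaled positions of the points $k$ with $X_k=1$. In both theorems, $\eta$ times the counting measure of the rescaled lattice converges vaguely to $|e|$ times the Lebesgue measure, wherever the origin is placed. When $\kappa\to0$ this is clear, because $\eta=\ep\kappa^{d-1}$. When $\kappa=1$ it is the uniform equidistribution on the torus of the lines of direction $e$. Thus the defects converge in law to $\cP$. By Skorokhod's theorem we may assume, in checking (H3), that they converge almost surely on bounded sets. The points of $\cP$ have distinct, noninteger times.

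\subsection*{Nonnegative bumps}
\begin{proof}[Proof of Theorem~\ref{thm:rep}]
Let $\cA_0(Y):=I(Y)$ if $Y$ is admissible, and $\cA_0(Y):=\infty$ otherwise. Then (H1) holds with $Z_j=0$, every curve being tame.

\emph{Connections.} Let the support of $\zeta$ be contained in the open ball of radius $D\geq1$ about $0$, and fix a unit vector $\nu\in E$. For $z=(i,y)$, let $m_z$ be the least integer $m\geq0$ such that
\[
[i-2,i+2]\times B(y+3mD\nu,D)
\]
contains no defect. These cylinders are disjoint and each is empty with probability at least $c$. Hence $m_z$ has exponential tails, uniformly in $\ep\geq0$. The \emph{lane} of $z$ is the segment $[i-1,i+1]\times\{y+3m_zD\nu\}$, and $\an_z$ is its midpoint. Following a lane costs nothing.

Suppose that two admissible paths stay in a ball of radius $r\geq1$ for $s\in[i,i+1]$. Let $n$ be the number of defects with time in $[i-1,i+2]$ and within distance $D$ of this ball. Some subinterval of $[i,i+1]$ of length $1/(n+1)$ contains none of their times in its interior. On its middle third we can pass linearly from one path to the other, at a cost at most $Cr^2(n+1)$.

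For $\ep>0$ the same construction joins two lanes, provided $r(n+1)\leq c/\ep$. Indeed the bumps have thickness $O(\ep)$ in $s$, and $|\xi|\leq1$ during the passage. If $r(n+1)>c/\ep$, we go straight through the bumps at unit speed, at a cost at most $C(r+1/\ep)/\ep$. In all cases the cost is at most $Cr^2(n+1)^2$. For the lanes of two points $z,z'$ at bounded distance we may take $r=C(1+m_z+m_{z'})$. Then $r$ and $n$ have bounded moments, which is (H2a).

For (H2b), a path with $I\leq KT$ has energy at most $2K/\beta$ on some interval $[i,i+1]\subset[0,\beta T]$. During this interval it stays within a distance $C(K,\beta)$ of some $y\in\Lambda$. We start from $\an_{(i,y)}$ and pass from its lane to the path as above. We do the same at the other end. Discarding the ends of the path lowers $I$. The two passages cost at most twice the maximum of polynomially many variables with bounded moments, which is $o(T)$ in probability. For (H2c), the lane of $0$ can be reached from the origin before the time of the first defect in the way.

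\emph{Local convergence.} Consider curves as in (H3a), and let $Y$ be given by Lemma~\ref{lem:gamma}(i), so that $I(Y)\leq m$. Suppose that $Y(s)\in y+\cK$ for some $(s,y)\in\cP$, the limit of lattice points $k_\ep$. Choose $x_*$ with $\zeta(x_*)>0$ and $\pi x_*=Y(s)-y$. Since $\kappa=1$, the curves pass within a distance $o(1)$ of $k_\ep+x_*$. In a fixed ball about this point, $\ell(v,x)+f(x)\geq c(1+|v|)$. Hence $\cA\geq c/\ep$, which is impossible. So $Y$ is admissible.

For (H3b), note that the anchors agree with those of the limit model for small $\ep$. Let $Y$ be an admissible path between two anchors, contained in a ball $B(0,r)$. Let $(s_j,y_j)$ be the finitely many points of $\cP$ in its time interval with $|y_j|\leq r+D+1$. Linear interpolation between the times $s_j$ lowers $I$ and preserves admissibility, so we may assume $Y$ polygonal. We pass the $j$-th bump along the straight line of velocity $e$ whose position relative to its center is exactly $Y(s_j)-y_j$. Both $\ell$ and this bump vanish on the line. We join these passages, each of bounded duration $t$, by Lemma~\ref{lem:gamma}(ii). Since $s$ increases, $f$ vanishes on the resulting curve, and $\cA\to I(Y)$.

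Theorem~\ref{thm:exchange} now gives the limit, because $\ep a=\eta^2$.

\emph{Positivity.} Let $\cK$ contain a ball of radius $3r_0$. Tile $\R\times E$ by boxes $[iT,(i+1)T]\times Q'$, with $Q'$ a unit cube. Call a box \emph{open} if some admissible path on its time interval starts in $Q'$ and has oscillation at most $r_0$. Cover $Q'$ by finitely many balls of radius $r_0$. With probability tending to $1$ as $T\to\infty$, each of the doubled balls is covered by a screen during the interval, and then the box is not open. The range of these events does not depend on $T$.

Fix $T$ large and suppose that $\Gamma_{\rm rep}=0$. Almost surely, along a sequence $n\to\infty$, there are admissible paths from $0$ on $[0,nT]$ with $I=o(n)$, and hence with total variation $o(n)$. Such a path meets at most $C(d)n$ boxes. By Lemma~\ref{lem:animal}, at most $n/2$ of them are open. Its oscillation therefore exceeds $r_0$ on at least $n/2$ intervals, a contradiction.

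Finally, if $d=2$, the change of variables $y=wy'$, $s=s'/(|e|w)$ leads to screens of length $1$ and intensity $1$. It multiplies the energy per unit time by $|e|^2w^4$.
\end{proof}

\subsection*{Bumps of arbitrary sign}
\begin{proof}[Proof of Theorem~\ref{thm:att}]
Let $\cA_0(Y)$ be $I(Y)$ minus $g$ times the number of points of $\cP$ on the graph of $Y$. Recall that now $a=1$.

\emph{Coercivity.} Fix $\lambda$. Suppose that a curve is in the support of the same bump at times $t_1<t_2$. Closing it by a segment and using \eqref{notrap}, we find, for small $\ep$,
\begin{equation}\label{loop}
\int_{t_1}^{t_2}(\ell+f-\lambda\ep)\,dt\geq c(t_2-t_1)-C .
\end{equation}
Applied to a single bump, between the first and the last visit, this shows that $g<\infty$. The same closing argument shows that $\cA-\lambda\tau$ is bounded below among the curves with given endpoints. For a curve within $1$ of the infimum, the left side of \eqref{loop} is at most $C$, since the arc could be replaced by a segment. Hence $t_2-t_1\leq C_0$, where $C_0$ does not depend on $\lambda$ and $\ep$.

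We call a curve tame if it spends a time at most $C_0$ in the support of each bump. Then (H1) holds, with $Z_j$ equal to $C$ times the number of bumps which meet the cell $j$. In the limit model we take for $Z_j$ the number of points of $\cP$ in the cell, multiplied by $g$.

\emph{Connections.} We take $\an_z=z$ and use straight segments. Their action is at most $C$ times one plus the number of defects nearby. This gives (H2a), (H2c) and the condition at the end of Section~3.

\emph{Local convergence.} Consider curves as in (H3a) and their limit $Y$. Let $s_1,\dots,s_n$ be the times of the points of $\cP$ on its graph, and fix a small $\rho>0$. In the rescaled variables the bumps shrink to points. So, for small $\ep$, the curves meet no bump other than these $n$, and they meet the $j$-th only when $|\sigma-s_j|\leq\rho$. The action of this arc is at least $-g$. On the other arcs we apply Lemma~\ref{lem:gamma}(i). Letting $\rho\to0$ gives $I(Y)-ng\leq m$.

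For (H3b) it suffices to consider polygonal paths with vertices in $\cP$. Almost surely their edges contain no other point of $\cP$. At each vertex we insert a translate of a fixed curve which is almost optimal in the definition of $g$, and we join these curves by Lemma~\ref{lem:gamma}(ii). The joining arcs meet no bump for small $\ep$. This proves (H3b).

Theorem~\ref{thm:exchange} applies, with $\ep a=\eta^{2/(d+1)}$. If $g=0$, then $\Gamma=0$. Otherwise let $y=\beta B^{1/2}y'$ and $s=\alpha s'$, where
\[
\beta^2=\alpha g\quad\text{and}\quad|e|\,(\det B)^{1/2}\alpha\beta^{d-1}=1 .
\]
The process becomes a unit Poisson process and $\cA_0$ becomes $g(\frac12\int|\dot Y'|^2-n(Y'))$. Thus $\Gamma=-c_d\,g/\alpha$, which is the stated formula. Finally, $S_0(0,(1,0))\leq0$, with strict inequality when there is a point of $\cP$ close to $(\frac12,0)$. Hence $\Gamma<0$ and $c_d>0$.
\end{proof}

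\section{Perturbations of small amplitude}

We now take $f=\delta V$, where
\begin{equation}\label{V}
\begin{cases}
V\text{ is $\Z^d$-stationary, has finite range, and is uniformly bounded in }C^2(\R^d),\\
\E[V(x)]=0\text{ for all }x\in\R^d .
\end{cases}
\end{equation}
For $y\in E$ we set
\[
\mathcal R(y):=\int_\R\int_Q\E\big[V(\Phi(x))\,V(\Phi(x+y+te))\big]\,dx\,dt .
\]
Let $W(s,y)$ be the centered Gaussian field which is a two-sided Brownian motion in $s$, with $\E[W(1,y)W(1,y')]=\mathcal R(y-y')$. It is continuous together with $D_yW$. For $Y\in H^1(0,T)$ we define
\[
\int_0^TW(ds,Y(s)):=W(T,Y(T))-\int_0^T\la D_yW(s,Y(s)),\dot Y(s)\ra\,ds .
\]

\begin{thm}\label{thm:weak}
Assume {\rm(T)} and \eqref{V}. Then
\[
\lim_{\delta\to0}\frac{\oH_{\delta V}-\oH}{\delta^{4/3}}=\Gamma_{\rm weak}(B,\mathcal R):=-\lim_{T\to\infty}\frac1T\inf_{Y(0)=0}\Big(I(Y)+\int_0^TW(ds,Y(s))\Big).
\]
The constant is finite, and it is positive if $\mathcal R\not\equiv0$.
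\end{thm}

The infimum is the Lax-Oleinik formula for a quadratic Hamilton-Jacobi equation in $d-1$ dimensions forced by $\partial_sW$. Brownian scaling in $s$ shows that
\begin{equation}\label{scaleB}
\Gamma_{\rm weak}(\lambda B,\mathcal R)=\lambda^{1/3}\,\Gamma_{\rm weak}(B,\mathcal R)\quad\text{for }\lambda>0 .
\end{equation}

\begin{cor}\label{cor:front}
Let $(c_1,U)$ be an $\R\times\R^d$-valued field which is centered, stationary under all translations, of finite range, and uniformly bounded in $C^2$. Let $\oH^\delta$ be the effective Hamiltonian of
\[
H^\delta(p,x):=(1+\delta c_1(x))|p|+\delta\la U(x),p\ra .
\]
For a unit vector $P$, set $V:=-c_1-\la U,P\ra$ and $\mathcal R(y):=\int_\R\E[V(0)V(y+tP)]\,dt$ for $y\in P^\perp$. Then the speed of fronts with normal $P$ satisfies
\[
\oH^\delta(P)=1+\Gamma_{\rm weak}({\rm Id},\mathcal R)\,\delta^{4/3}+o(\delta^{4/3}).
\]
\end{cor}

\begin{proof}[Proof of Theorem~\ref{thm:weak}]
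Recall that $\ep=a=\theta=\delta^{2/3}$ and $\kappa=1$, so that $\cA=\cE+\ep^{1/2}\int V(\gamma)\,dt$.

\emph{Convergence of the medium.} If the origin is placed at $x_\ep$, we set
\[
W_\ep(s,y):=\ep^{1/2}\int_0^{s/\ep}V(x_\ep+y+te)\,dt .
\]
The integrand is bounded, centered and of finite range in $t$, and the same is true of its first two derivatives in $y$. Rosenthal's inequality gives, on bounded sets and for every $q\geq2$,
\[
\|W_\ep(s,y)-W_\ep(s',y')\|_{L^q}+\|D_yW_\ep(s,y)-D_yW_\ep(s',y')\|_{L^q}\leq C_q\big(|s-s'|^{1/2}+|y-y'|\big).
\]
By Kolmogorov's criterion, $(W_\ep,D_yW_\ep)$ is tight in the locally uniform topology, and its suprema on bounded sets have bounded moments. The function $x\mapsto\int_\R\E[V(x)V(x+y+te)]\,dt$ is continuous and periodic. Its averages along long segments of direction $e$ therefore converge uniformly to $\mathcal R(y)$. Hence the covariance of $W_\ep$ converges to that of $W$. By the central limit theorem for finitely dependent variables, $(W_\ep,D_yW_\ep)$ converges in law to $(W,D_yW)$. In checking (H3) we assume that the convergence is almost sure.

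\emph{An integration by parts.} Define
\[
w_\ep(x):=\ep^{1/2}\int_0^{1/\ep}(1-\ep t)V(x-te)\,dt\quad\text{and}\quad G_\ep(x):=\ep^{1/2}\int_0^{1/\ep}V(x-te)\,dt .
\]
Then $\la Dw_\ep,e\ra=\ep^{1/2}V-\ep G_\ep$. In the rescaled coordinates,
\begin{equation}\label{wG}
w_\ep(s,y)=W_\ep(s,y)-\int_{s-1}^sW_\ep(r,y)\,dr,\qquad G_\ep(s,y)=W_\ep(s,y)-W_\ep(s-1,y).
\end{equation}
Moreover $|Dw_\ep|+|G_\ep|\leq C\ep^{-1/2}$, and $Dw_\ep=D_yw_\ep+O(\ep^{1/2})$ uniformly. We subtract from $\cA$ the increment of the bounded function $w_\ep$ and keep the same notation. With $\xi=\dot\gamma-e$, this gives
\begin{equation}\label{gauge}
\cA=\cE+\int\big(G_\ep(\gamma)-\la Dw_\ep(\gamma),\xi/\ep\ra\big)\,d\sigma .
\end{equation}
Let $w$ and $G$ be defined from $W$ as in \eqref{wG}. The limit model is
\[
\cA_0(Y):=I(Y)+\int\big(G(s,Y)-\la D_yw(s,Y),\dot Y\ra\big)\,ds .
\]

\emph{The hypotheses.} All curves are tame. By \eqref{quad} and $|Dw_\ep|\leq C\ep^{-1/2}$,
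\[
|Dw_\ep|\,|\xi|/\ep\leq\tfrac12\ep^{-2}\ell+C|Dw_\ep|^2 .
\]
Hence $\cA(J)\geq\frac12\cE(J)-\int_JF\,d\sigma$, where $F:=|G_\ep|+C|Dw_\ep|^2\leq C/\ep$.

Let $J$ be as in (H1), and let $J'\subset J$ be the set of times which are not records. The total increment of $s$ on $J'$ is nonpositive. Therefore $\int_{J'}|\xi|\,dt\geq|e|\,|J'|$, and by \eqref{quad} $|J'|\leq C\int_J\ell\,dt$. The set of times in $J$ with $|\xi|\geq|e|/2$ obeys the same bound. These two sets thus have rescaled duration at most $C\ep^2\cE(J)$, and they contribute at most $C\ep\,\cE(J)$ to the integral of $F$. At almost every other time of $J$, the running maximum of $s$ equals $s$ and has derivative at least $1/2$ in $\sigma$. So these times have rescaled duration at most $2$ in each cell. This proves \eqref{H1}, with $Z_j$ twice the supremum of $F$ on the cell $j$. For the limit model the same bound is immediate.

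For (H2) we take $\an_z=z$ and straight segments. Their action is at most $C$ times one plus a local supremum of $|G_\ep|+|Dw_\ep|$, or of $|G|+|D_yw|$ in the limit model. Along the curves of Lemma~\ref{lem:gamma}, the coefficients in \eqref{gauge} converge uniformly, $\xi/\ep$ is bounded in $L^1$, and $\pi\xi/\ep\rightharpoonup\dot Y$. So the integral in \eqref{gauge} converges to the one in $\cA_0$. This gives (H3a). It also gives (H3b), because $\cA_0$ is continuous in $H^1$ and polygonal paths are dense.

\emph{Conclusion.} Theorem~\ref{thm:exchange} applies, with $\ep a=\delta^{4/3}$. The function $W-w$ is $C^1$, with $\partial_s(W-w)=G$. Hence
\[
\cA_0(Y)=I(Y)+\int_0^TW(ds,Y(s))-w(T,Y(T))+w(0,Y(0)).
\]
For every $\rho>0$, $\sup_y(|w(T,y)|-\rho|y|)$ is finite and its law does not depend on $T$. By \eqref{apriori0}, the boundary terms do not affect the limit \eqref{Gamma}. Thus $\Gamma=-\Gamma_{\rm weak}$.

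Suppose that $\mathcal R\not\equiv0$. Since $\mathcal R$ is positive definite and compactly supported, $D^2\mathcal R(0)\neq0$. The action of the zero path on $[0,1]$ is centered. Its first variation in a direction $h\in C_c^\infty((0,1);E)$ is $-\int\la D_yW(s,0),\dot h\ra\,ds$, which is a nondegenerate Gaussian variable for a suitable $h$. So almost surely the zero path is not optimal, and $\Gamma\leq\E[S_0(0,(1,0))]<0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:front}]
For convex coercive Hamiltonians, the effective Hamiltonian at $P$ is the infimum of $\operatorname{ess\,sup}_xH(P+Du,x)$ over the Lipschitz, strictly sublinear functions $u$; see \cite{AS}. It is therefore monotone in $H$, and that of $\frac12(H^\delta)^2$ is $\frac12(\oH^\delta)^2$. We have
\[
\tfrac12H^\delta(P+q,x)^2=\tfrac12+\la P,q\ra+\tfrac12|q|^2-\delta V(x)+O(\delta|q|+\delta|q|^2+\delta^2).
\]
For fixed $\rho\in(0,1)$ and small $\delta$, this lies between the two functions
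\[
\tfrac12+\la P,q\ra+\tfrac12(1\pm\rho)|q|^2-\delta V(x)\pm C\delta^2/\rho .
\]
The medium is stationary under all translations. We may thus rotate the coordinates so that the components of $P$ are rationally independent. Then Theorem~\ref{thm:weak} applies with $e=-P$ and $B=(1\pm\rho){\rm Id}$. We conclude by \eqref{scaleB}, letting $\rho\to0$.
\end{proof}

\section{Dilute perturbations of a periodic orbit}

We return to $f=\zeta_\eta$, now under (O) and with $\zeta\geq0$. For $y,y'\in\Lambda$ and large $R$, we define
\begin{align*}
b(y)&:=\inf\Big\{\int\ell\,dt:\ \gamma\text{ goes from }\cO_0\text{ to }\cO_y\Big\},\\
h(y,y')&:=\inf\Big\{\int(\ell+\zeta)\,dt:\ \gamma\text{ goes from }\cO_y\cap\{\la x,e\ra\leq-R\}\text{ to }\cO_{y'}\cap\{\la x,e\ra\geq R\}\Big\}.
\end{align*}
Following a line away from the bump costs nothing, so $h$ does not depend on $R$. Also $h(y,y)=0$ for all but finitely many $y$. By \eqref{forms},
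\begin{equation}\label{hb}
h(y,y')\geq b(y'-y)\geq c|y'-y| .
\end{equation}

Let $\cP$ consist of independent Poisson processes of rate $1/T_0$ on the sets $\R\times\{y\}$, $y\in\Lambda$. For a piecewise constant path $Y$ in $\Lambda$ we set
\[
\cA_0(Y):=\sum_{(s,y)\in\cP}h\big(Y(s-)-y,\,Y(s+)-y\big)+\sum_{\text{other }s}b\big(Y(s+)-Y(s-)\big).
\]
The value predicted by the one-defect problem is
\[
\Gamma_1:=\frac1{T_0}\sum_{y\in\Lambda}h(y,y).
\]
It is the cost per unit time of passing each defect optimally and returning to the same line.

\begin{thm}\label{thm:orb}
Assume {\rm(O)} and $\zeta\geq0$. Then $\lim_{\eta\to0}(\oH-\oH_\eta)/\eta=\Gamma$, where $\Gamma$ is given by \eqref{Gamma}. If $\zeta$ is positive at some point of some line, then $0<\Gamma<\Gamma_1$.
\end{thm}

If $\zeta$ vanishes on all the lines, then of course $\oH_\eta=\oH$.

In the plane we identify $\Lambda$ with $\Z$ and write $b_\pm:=b(\pm1)$. We call $\zeta$ a \emph{wall} of height $M$ if it vanishes outside the open strip between $\cO_{-1}$ and $\cO_1$, and if
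\[
\zeta\geq M\operatorname{dist}(\cdot,\cO_{-1}\cup\cO_1)\quad\text{in the part of the strip where }|\la x,e\ra|\leq1 .
\]

\begin{cor}\label{cor:wall}
Assume {\rm(O)} and $d=2$. For every wall of sufficiently large height,
\[
\lim_{\eta\to0}\frac{\oH-\oH_\eta}\eta=\frac{b_+b_-}{T_0(b_++b_-)},\qquad\text{while}\quad\Gamma_1=\frac{b_++b_-}{T_0}.
\]
\end{cor}

Thus the one-defect formula is too large by a factor of at least $4$ in this case.

\begin{proof}[Proof of Theorem~\ref{thm:orb}]
The lattice points with a given projection $y$ are spaced by $\eta T_0$ in $s$. Hence the defects converge in law to $\cP$, and we couple them so that the convergence is almost sure on bounded sets. Hypothesis (H1) follows from $f\geq0$ and \eqref{hb}. For $\ep>0$ we take for $\an_{(i,y)}$ a point of $\cO_y$ with $s=i$. To join two neighboring anchors we follow one line, cross over by a segment, and follow the other line. This costs at most $C$ times one plus the number of defects nearby. The same bound holds in the limit model, and (H2) follows.

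Consider curves as in (H3a). Only finitely many defects are within reach of them. Let their limits be $(s_j,y_j)$, with $0<s_1<\dots<s_n<T$. These times cut $[0,T]$ into $n+1$ gaps. By \eqref{length}, the curves spend a time of order $1/\ep$ in the middle third of each gap. Since $\int\ell\,dt$ is bounded and $\ell$ is bounded below away from the lines, they pass there within a distance $o(1)$ of a line. Along a subsequence these lines are fixed, say $\cO_{Y_0},\dots,\cO_{Y_n}$. Adding two segments of length $o(1)$, we see that the arc between two consecutive passages has action at least
\[
h(Y_{j-1}-y_j,\,Y_j-y_j)-o(1).
\]
The path equal to $Y_j$ on the $j$-th gap therefore has $\cA_0\leq m$. For (H3b), we concatenate pieces of lines with translates of fixed curves which are almost optimal in the definitions of $b$ and $h$. By \eqref{hb} and the absence of defects at any given time, the jumps of a limit path may be assumed to occur either at the times of the defects within reach of these curves or away from them. Theorem~\ref{thm:exchange} now gives the limit.

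Suppose that $\zeta>0$ at a point of $\cO_{y_*}$. A curve with small $\int\ell\,dt$ cannot leave a thin tube around this line, because $\ell\geq c(1+|v|)$ away from the lines. It must then cross a part of the tube where $\ell+\zeta\geq c(1+|v|)$. Thus $h(y_*,y_*)>0$. We repeat the positivity argument of Theorem~\ref{thm:rep}, calling a box open if some constant path in it has zero action. This has small probability for large $T$. If $\Gamma=0$, there are paths on $[0,nT]$ with $\cA_0=o(n)$, and hence with total variation $o(n)$. At least $n/2$ of their intervals start in a box which is not open, and each of these contributes at least $c$ to the action. This contradiction proves that $\Gamma>0$.

The zero path on $[0,1]$ has expected action $\Gamma_1$. Fix a line $\cO_y$ so distant that no defect affects both it and $\cO_0$. With positive probability, the constant path $y$ has zero action on $[0,1]$ while the zero path has action larger than $b(y)+b(-y)$. It is then cheaper to jump to $y$ and back. Hence $\Gamma\leq\E[S_0(0,(1,0))]<\Gamma_1$.
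\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:wall}]
A curve between two lines crosses all the intermediate ones. Therefore $b(\pm j)=jb_\pm$ for $j\geq0$. We claim that, for large $M$,
\begin{equation}\label{wall}
h(y,y')=\min_{l\neq0}\big(b(l-y)+b(y'-l)\big).
\end{equation}
The inequality $\leq$ follows by passing the wall on $\cO_l$. The opposite one is clear for curves which touch a line other than $\cO_0$. There remain the curves from $\cO_0$ to $\cO_0$ which stay in the strip and have $\int\ell\,dt\leq b_++b_-$. Such a curve needs a time at least $c$ to cross $\{|\la x,e\ra|\leq1\}$. Let $r$ be its least distance to $\cO_{-1}\cup\cO_1$ in this region. Then $\int\zeta\,dt\geq cMr$. Inserting a round trip of length $2r$ to the nearer line shows that $\int\ell\,dt\geq b_++b_--Cr$. This proves \eqref{wall} when $M\geq C/c$, and in particular it gives the value of $\Gamma_1$.

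Let $u_0:\Z\to\R$ be independent of $\cP$, with $u_0(0)=0$ and with i.i.d. increments $u_0(y+1)-u_0(y)$. They are equal to $b_-$ with probability $p:=b_+/(b_++b_-)$ and to $-b_+$ otherwise, so they are centered. Set
\[
u(s,y):=\inf\big\{\cA_0(Y)+u_0(Y(T)):\ Y\text{ a path on }[s,T],\ Y(s)=y\big\}.
\]
By \eqref{wall} and dynamic programming, as $s$ decreases $u(s,y)$ changes only at the points of $\cP$ on $\R\times\{y\}$, where it becomes
\[
\min\big(u(s,y+1)+b_+,\ u(s,y-1)+b_-\big).
\]
This has an effect only at a local minimum, where it exchanges the two adjacent increments and raises $u$ by $b_++b_-$. So the increments evolve as the totally asymmetric simple exclusion process, for which the Bernoulli product measures are invariant. Consequently
\[
\E[u(0,0)]=(b_++b_-)\,p(1-p)\,\frac T{T_0}=\frac{b_+b_-}{b_++b_-}\,\frac T{T_0}.
\]
Since $u_0(y)=o(|y|)$, \eqref{Gamma} and \eqref{apriori0} give $u(0,0)/T\to\Gamma$ in probability. The convergence holds also in $L^1$, because $u(0,0)$ is nonnegative and at most $b_++b_-$ times a Poisson variable of mean $T/T_0$. The formula follows.
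\end{proof}

\begin{thebibliography}{99}

\bibitem{AcLB} Y. Achdou and C. Le Bris, \emph{Homogenization of some periodic Hamilton-Jacobi equations with defects}, arXiv:2211.16157.

\bibitem{ALB} A. Anantharaman and C. Le Bris, \emph{A numerical approach related to defect-type theories for some weakly random problems in homogenization}, Multiscale Model. Simul. 9 (2011), 513--544.

\bibitem{AS} S. N. Armstrong and P. E. Souganidis, \emph{Stochastic homogenization of level-set convex Hamilton-Jacobi equations}, Int. Math. Res. Not. (2013), 3420--3449.

\bibitem{BCK} Y. Bakhtin, E. Cator and K. Khanin, \emph{Space-time stationary solutions for the Burgers equation}, J. Amer. Math. Soc. 27 (2014), 193--238.

\bibitem{BEG} A.-L. Basdevant, N. Enriquez and L. Gerin, \emph{Distances in the highly supercritical percolation cluster}, Ann. Probab. 41 (2013), 4342--4358.

\bibitem{BGT1} A.-L. Basdevant, J.-B. Gou\'er\'e and M. Th\'eret, \emph{First-order behavior of the time constant in Bernoulli first-passage percolation}, Ann. Appl. Probab. 32 (2022).

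\bibitem{BGT2} A.-L. Basdevant, J.-B. Gou\'er\'e and M. Th\'eret, \emph{First-order behavior of the time constant in non-isotropic continuous first-passage percolation}, preprint.

\bibitem{CLS} P. Cardaliaguet, C. Le Bris and P. E. Souganidis, \emph{Perturbation problems in homogenization of Hamilton-Jacobi equations}, J. Math. Pures Appl. 117 (2018), 221--262; arXiv:1701.05440.

\bibitem{CK} J. T. Cox and H. Kesten, \emph{On the continuity of the time constant of first-passage percolation}, J. Appl. Probab. 18 (1981), 809--819.

\bibitem{DG} M. Duerinckx and A. Gloria, \emph{Analyticity of homogenized coefficients under Bernoulli perturbations and the Clausius-Mossotti formulas}, Arch. Ration. Mech. Anal. 220 (2016), 297--361.

\bibitem{EKMS} W. E, K. Khanin, A. Mazel and Ya. Sinai, \emph{Invariant measures for Burgers equation with stochastic forcing}, Ann. of Math. 151 (2000), 877--960.

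\bibitem{FS} A. Fathi and A. Siconolfi, \emph{Existence of $C^1$ critical subsolutions of the Hamilton-Jacobi equation}, Invent. Math. 155 (2004), 363--388.

\bibitem{KA} A. R. Kerstein and W. T. Ashurst, \emph{Propagation rate of growing interfaces in stirred fluids}, Phys. Rev. Lett. 68 (1992), 934--937.

\bibitem{LPV} P.-L. Lions, G. Papanicolaou and S. R. S. Varadhan, \emph{Homogenization of Hamilton-Jacobi equations}, unpublished manuscript, 1987.

\bibitem{M} J. B. Martin, \emph{Linear growth for greedy lattice animals}, Stochastic Process. Appl. 98 (2002), 43--66.

\bibitem{MK} J. R. Mayo and A. R. Kerstein, \emph{Scaling of Huygens-front speedup in weakly random media}, Phys. Lett. A 372 (2007), 5--11.

\bibitem{P} J. P\"oschel, \emph{Integrability of Hamiltonian systems on Cantor sets}, Comm. Pure Appl. Math. 35 (1982), 653--696.

\bibitem{RT} F. Rezakhanlou and J. E. Tarver, \emph{Homogenization for stochastic Hamilton-Jacobi equations}, Arch. Ration. Mech. Anal. 151 (2000), 277--309.

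\bibitem{S} P. E. Souganidis, \emph{Stochastic homogenization of Hamilton-Jacobi equations and some applications}, Asymptot. Anal. 20 (1999), 1--11.

\end{thebibliography}

\end{document}
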